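# The sharp nonlocal Willmore inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that balls are the unique minimizers of the scale-invariant nonlocal Willmore energy $\int_{\partial E}|H_s|^{(n-1)/s}$, in every dimension $n\ge2$ and for every $s\in(0,1)$. No convexity, connectedness or topological assumption is made. The theorem covers all bounded $C^{1,\alpha}$ sets with $\alpha>s$. We show that it fails in the plane for every $\alpha<s$ if the curvature is defined almost everywhere. The proof reduces the problem to a local elliptic equation, for which we find a divergence inequality.

## 1. Introduction

Throughout, $n\ge2$, $m=n-1$ and $0<s<1$. Integrals over hypersurfaces are taken with respect to surface measure. The nonlocal mean curvature of Caffarelli, Roquejoffre and Savin [CRS] is
$$H_s(z)=H_s^E(z)=\mathrm{p.v.}\int_{\mathbb R^n}\frac{\chi_{E^c}(y)-\chi_E(y)}{|y-z|^{n+s}}\,dy,\qquad z\in\partial E .$$
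For the unit ball it equals
$$h=\frac{2^{1-s}\pi^{m/2}\,\Gamma(\frac{1-s}2)}{s\,\Gamma(\frac{n-s}2)}.$$
The nonlocal Willmore energies $W_{s,q}(E)=\int_{\partial E}|H_s|^q$ were introduced by Blatt, Giacomin, Scheuer and Schikorra [BGSS]. They are scale invariant exactly when $q=m/s$. For the classical mean curvature, the Fenchel–Willmore–Chen inequality $\int|H/m|^m\ge|S^m|$ says that spheres minimize the scale-invariant energy [Ch]. We prove its nonlocal counterpart.

### Previous results

* Cabré, Cozzi and Csató [CCC] proved $\int_{\partial E}H_s\ge c|\partial E|^{1-s/m}$ for convex bodies. This gives a non-sharp lower bound for $W_{s,m/s}$ on convex bodies.
* Giacomin and Schikorra [GS] proved that $W_{s,1/s}$ has a minimizer among convex planar $C^1$ curves. They call convexity "an unsatisfying but for now seemingly unavoidable assumption".
* Döhrer and Dohmen [DD] proved that discs uniquely minimize $W_{s,q}$, $q\ge1$, among convex planar sets of given perimeter. Their proof uses tangent-point energies. Dohmen and von der Mosel [DM] proved that round hyperspheres minimize a large family of tangent-point energies.
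* Julin and Palatucci [JP] showed that convexity cannot always be removed. For $1\le q<m/(ns)$, the infimum of $W_{s,q}$ among smooth bounded sets of given perimeter is zero.

The role of convexity is visible in the formula
$$H_s(z)=\frac2s\int_{\partial E}\frac{(y-z)\cdot\nu(y)}{|y-z|^{n+s}},\tag{1.1}$$
where $\nu$ is the outer normal. It follows from the divergence theorem when $E$ is bounded and Lipschitz, and smooth near $z$. For convex sets the integrand is a nonnegative tangent-point kernel. In general it changes sign, and different parts of the boundary cancel. To my knowledge, no positive lower bound for $W_{s,m/s}$ was known without convexity, even for smooth planar curves.

### New results

Let $E\subset\mathbb R^n$ be a nonempty bounded open set with Lipschitz boundary. For almost every $z\in\partial E$ put
$$\Pi_z=\{y:(y-z)\cdot\nu(z)<0\},\qquad M(z)=\int_{E\triangle\Pi_z}|y-z|^{-n-s}dy .$$
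If $M(z)<\infty$, then $H_s(z)=2\int(\chi_{\Pi_z}-\chi_E)|y-z|^{-n-s}dy$. We call $E$ *admissible* if $M\in L^{m/s}(\partial E)$.

Every bounded $C^{1,\alpha}$ set with $\alpha>s$ is admissible, since $M$ is then bounded. Every convex body of finite energy is admissible, since then $2M=H_s$.

**Theorem 1.** *Every admissible set $E\subset\mathbb R^n$ satisfies*
$$\int_{\partial E}(H_s^+)^{\frac{n-1}s}\ \ge\ h^{\frac{n-1}s}\,|S^{n-1}|,\tag{1.2}$$
*where $H_s^+=\max(H_s,0)$. Equality holds if and only if $E$ is a ball.*

Hölder's inequality then settles all larger exponents.

**Corollary 2.** *If $q\ge m/s$ and $E$ is admissible, then*
$$W_{s,q}(E)\ge h^q\,|S^m|^{sq/m}\,|\partial E|^{1-sq/m},$$
*with equality if and only if $E$ is a ball.*

By [JP], some restriction on $q$ is necessary. The regularity hypothesis cannot be dropped either.

**Theorem 3.** *Let $n=2$ and $0<\alpha<s$. There is a $C^{1,\alpha}$ Jordan domain $E$, whose boundary is smooth outside a closed set of length zero, such that $W_{s,1/s}(E)<W_{s,1/s}(B_1)$.*

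### Method

The curvature $H_s$ is the second coefficient in the boundary expansion of the potential $\int_E|x-y|^{-n-s}dy$. A negative power of this potential is a supersolution of a *local* equation $u\Delta u=\Psi(|\nabla u|)$, and it is a solution when $E$ is a ball (§§2–3). The moment argument behind this step comes from the work of Gustafsson and Putinar [GP] and Tkachev [T1, T2] on the exponential transform and Riesz potentials.

For solutions of this equation we construct a vector field with nonpositive divergence (§4). Its flux near $\partial E$ is bounded by the normalized Willmore energy, and its flux at infinity is $|S^m|$ (§§5–7). This step is inspired by the proofs of the classical inequality through harmonic functions, due to Agostiniani and Mazzieri [AM] and Cederbaum and Miehe [CM].

We write $f\asymp g$ if $f/g$ lies between two positive constants.

## 2. The potential of a ball

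For $x\notin\overline E$ let
$$V_E(x)=\int_E|x-y|^{-n-s}\,dy .$$
For a half-space at distance $d$ from $x$, this equals $c_0d^{-s}$ with $c_0=c_0(n,s)>0$. Define
$$u_E=(V_E/c_0)^{-1/s}\ \text{ outside }\overline E,\qquad u_E=0\ \text{ on }\overline E .$$
If $E\subset F$, then $u_F\le u_E$. If $E$ is bounded and Lipschitz, then
$$u_E\asymp\operatorname{dist}(\cdot,E)\ \text{ near }E,\qquad u_E\asymp|x|^\gamma\ \text{ near infinity},\qquad\gamma:=\frac{n+s}s.\tag{2.1}$$
The first estimate uses the interior cone condition.

Write $V_{B_1}(x)=v(|x|)$ and $u_{B_1}(x)=U(|x|)$. By scaling,
$$u_{B_R(x_0)}(x)=R\,U(|x-x_0|/R).$$
For $t>1$ set
$$\lambda(t)=t-\frac{U(t)}{U'(t)}=t+\frac{s\,v(t)}{v'(t)} .$$

**Lemma 4.**

(a) *We have $0<\lambda'<\lambda/t<1$. Both $\lambda'$ and $\lambda/t$ tend to $1-1/\gamma$ as $t\to\infty$.*

(b) *As $t\downarrow1$,*
$$\lambda-1\asymp(t-1)^{1+s},\qquad \lambda'\asymp(t-1)^s,\qquad \lambda''=O((t-1)^{s-1}),\qquad \frac{U(t)}{t-1}\to1 .$$

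(c) *We have $U''/U'=\lambda'/(t-\lambda)$, and $U'$ is an increasing diffeomorphism of $(1,\infty)$ onto itself.*

*Proof.* Let $\sigma=(n+s)/2$ and $D=1+t^2-2t\omega_1$ for $\omega\in S^m$. Put
$$a_0(t)=\int_{S^m}D^{-\sigma},\qquad a_1(t)=\int_{S^m}\omega_1D^{-\sigma}.$$
Differentiating the potential of a ball with respect to its radius and its centre gives $a_0=-sv-tv'$ and $a_1=-v'>0$. Hence
$$\lambda=a_0/a_1,\qquad a_0'-ta_1'=(1+s)a_1 .\tag{2.2}$$
Since $-\Delta_{S^m}\omega_1=m\omega_1$, integration by parts gives $ma_1=2\sigma t\int(1-\omega_1^2)D^{-\sigma-1}$. Using $(t-\omega_1)^2=D-(1-\omega_1^2)$, we get
$$ta_0'-a_1'=-2\sigma\int_{S^m}(t-\omega_1)^2D^{-\sigma-1}=-(n+s)a_0+\frac mt a_1.\tag{2.3}$$

(a) The function $t^{n+s}v(t)$ is even and holomorphic in $1/t$ on the unit disc. Thus $v=\sum_{j\ge0}v_jt^{-n-s-2j}$ with $v_0=|B_1|$. Equation (2.3) says
$$v''+\frac mtv'=(t\partial_t+n+s)(t\partial_t+s)v,$$
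so
$$(2j+2)(2j+2+n)\,v_{j+1}=(2j+n+s)(2j+2+s)\,v_j .$$
Therefore all $v_j$ are positive.

The quantity $-tv'/v$ is the mean of the numbers $n+s+2j$ with weights $v_jt^{-2j}$. Its derivative with respect to $\log t$ is minus their variance, hence negative. As $t\to\infty$, the mean tends to $n+s$ and the variance tends to $0$. Since $\lambda/t=1-s/(-tv'/v)$, this proves all of (a) except $\lambda'>0$.

For that, note that $1/\lambda$ is the mean of $\omega_1$ with weight $(1-\tau\omega_1)^{-\sigma}$, where $\tau=2t/(1+t^2)$. Its $\tau$-derivative is the covariance of $\omega_1$ and $\sigma\omega_1/(1-\tau\omega_1)$. Both are strictly increasing in $\omega_1$, so the covariance is positive. Since $d\tau/dt<0$, we get $\lambda'>0$.

(b) Since $D=(t-1)^2+t|\omega-e_1|^2$, we have
$$a_0\asymp(t-1)^{-1-s},\qquad a_0-a_1=\tfrac12\int_{S^m}|\omega-e_1|^2D^{-\sigma}\asymp1 .$$
So $\lambda-1\asymp(t-1)^{1+s}$. Solving (2.2) and (2.3) for $a_0',a_1'$ gives
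$$(t^2-1)\lambda'=(\lambda-1)\big((n+s)\lambda-m+1+s\big)-\frac{m\lambda(t-1)^2}{t}.$$
The factor multiplying $\lambda-1$ tends to $2+2s$. This identity and its derivative give the claims on $\lambda'$ and $\lambda''$. Finally, $(t-1)^sv(t)\to c_0$ by rescaling and monotone convergence.

(c) Differentiate $U'=U/(t-\lambda)$ to get the identity, which shows $U''>0$. By (b), $U'\to1$ as $t\downarrow1$. By (2.1), $U'\ge U/t\to\infty$ as $t\to\infty$. ∎

Define $\Psi:[0,\infty)\to[0,\infty)$ by $\Psi=0$ on $[0,1]$ and
$$\Psi(U'(t))=U\Big(U''+\frac mtU'\Big)=U'(t)^2\Big(\lambda'+m\,\frac{t-\lambda}t\Big).\tag{2.4}$$
This function is smooth on $(1,\infty)$. As $t\downarrow1$, the right side of (2.4) tends to $0$ and its derivative is $O((t-1)^{s-1})$, while $U''\asymp(t-1)^{s-1}$. So $\Psi$ is locally Lipschitz on $[0,\infty)$. By Lemma 4(a),
$$0\le\Psi(p)\le Cp^2,\qquad\lim_{p\to\infty}\frac{\Psi(p)}{p^2}=\theta:=1+\frac{n-2}\gamma.\tag{2.5}$$
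By construction, for every ball $B$ the function $u_B$ solves
$$u\,\Delta u=\Psi(|\nabla u|)\tag{2.6}$$
outside $\overline B$. Positive constants are solutions too.

**The osculating ball.** Let $u$ be any positive $C^2$ function, and put $p=|\nabla u|$. Where $p>1$, define $N,t,R,r$ by
$$N=\frac{\nabla u}p,\qquad U'(t)=p,\qquad R\,U(t)=u,\qquad r=tR.\tag{2.7}$$
The ball $B=B_R(x-rN)$ satisfies $x\notin\overline B$, $u_B(x)=u(x)$ and $\nabla u_B(x)=\nabla u(x)$. We also have
$$\frac1r=\frac{U(t)}{t\,u},\qquad\frac up=r\,\frac{t-\lambda}t.\tag{2.8}$$
The function $U(t)/t$ is increasing, because $U'/U=1/(t-\lambda)>1/t$.

## 3. Every set gives a supersolution

**Proposition 5.** *If $E$ is a nonempty bounded open set, then $u_E\Delta u_E\le\Psi(|\nabla u_E|)$ outside $\overline E$.*

*Proof.* Take the point to be the origin, and let $d\mu=|y|^{-n-s-2}dy$. For any set $F$ at positive distance from $0$,
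$$V_F(0)=\int_F|y|^2d\mu,\qquad\nabla V_F(0)=(n+s)\int_Fy\,d\mu,\qquad\Delta V_F(0)=(n+s)(s+2)\,\mu(F).$$
With $u=u_F$ and $p=|\nabla u|$, the chain rule gives
$$|\nabla V_F|=c_0s\,u^{-s-1}p,\qquad\Delta V_F=c_0s\,u^{-s-2}\big((s+1)p^2-u\Delta u\big).\tag{3.1}$$
From now on $u=u_E$.

Suppose $p>1$, and let $B=B_R(x_0)$ be the osculating ball at $0$. Then $E$ and $B$ have the same $\mu$-integrals of $|y|^2$ and of $y$. Moreover,
$$(\chi_E-\chi_B)(y)\,\big(|y-x_0|^2-R^2\big)\ge0\quad\text{for all }y.$$
Integration against $\mu$ gives $(|x_0|^2-R^2)(\mu(E)-\mu(B))\ge0$. Since $|x_0|>R$, we get $\Delta V_E(0)\ge\Delta V_B(0)$. By (3.1), $u\Delta u\le u_B\Delta u_B=\Psi(p)$.

Suppose $0<p\le1$. Choose the half-space $\Pi=\{y\cdot e>d\}$, $|e|=1$, with $\nabla V_\Pi(0)=\nabla V_E(0)$. Thus $d=u\,p^{-1/(1+s)}$. Integrating $(\chi_E-\chi_\Pi)(d-y\cdot e)\ge0$ gives $\mu(E)\ge\mu(\Pi)$. Hence
$$\Delta V_E(0)\ge c_0s(s+1)\,u^{-s-2}p^{\frac{s+2}{s+1}}\ge c_0s(s+1)\,u^{-s-2}p^2 .$$
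By (3.1), $\Delta u\le0$. If $p=0$, the same conclusion follows from $\Delta V_E>0$. ∎

## 4. A divergence inequality

Put $k(t)=m\lambda/t-\lambda'$, which is positive by Lemma 4(a). Define
$$b(t)=1-\exp\Big(-\int_1^t\frac{k(\tau)}{\tau\lambda'(\tau)}\,d\tau\Big).$$
The integral converges by Lemma 4(b), since $s<1$. We have
$$0<b<1,\qquad b'>0,\qquad t\lambda'b'=k(1-b),\qquad b\asymp(t-1)^{1-s}\ \text{ as }t\downarrow1.\tag{4.1}$$

Let $u$ be a positive $C^2$ solution of (2.6), and let $G=\{|\nabla u|>1\}$. Then $u$ is smooth in $G$. There we use the notation (2.7), and we evaluate $\lambda,k,b$ at $t$. Let $A$ be the second fundamental form of the level sets of $u$, let $\mathring A$ be its trace-free part, and let $H=\operatorname{div}N$ be its trace. Set
$$X=\nabla\log R,\qquad Z=r^{-m}N+b\,r^{1-m}\lambda'X .$$

**Proposition 6.** *In $G$ we have*
$$\lambda'X=\Big(H-\frac mr\Big)N-\nabla_NN\tag{4.2}$$
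*and*
$$-\operatorname{div}Z\ \ge\ \mathcal Q[u]:=r^{1-m}\Big(b\,|\mathring A|^2+b'\lambda'(t-\lambda)|X|^2\Big)\ \ge\ 0.\tag{4.3}$$

*Proof.* Write $\xi=X\cdot N$. Differentiating $u=RU(r/R)$ and dividing by $p$ gives $N=\nabla r-\lambda\nabla R$. Hence
$$\nabla\log r=\frac Nr+\frac\lambda tX,\qquad\nabla t=\frac trN-(t-\lambda)X.\tag{4.4}$$
By Lemma 4(c),
$$\nabla\log p=\frac{t\lambda'}{(t-\lambda)r}N-\lambda'X .$$
By (2.4), (2.6) and (2.8),
$$H+N\cdot\nabla\log p=\frac{\Delta u}p=\frac{t\lambda'}{(t-\lambda)r}+\frac mr .$$
Also, $\nabla_NN$ is the part of $\nabla\log p$ orthogonal to $N$. Therefore
$$H=\frac mr+\lambda'\xi,\qquad\nabla_NN=-\lambda'(X-\xi N).\tag{4.5}$$
This proves (4.2).

Let $Y=\lambda'X$. We use the identity
$$\operatorname{div}(HN-\nabla_NN)=H^2-\sum_{i,j}\partial_iN_j\,\partial_jN_i=H^2-|A|^2=\tfrac{m-1}mH^2-|\mathring A|^2 .$$
With (4.2), (4.4) and (4.5), it gives
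$$\begin{aligned}\operatorname{div}Y&=\frac{m-1}mH^2-|\mathring A|^2-\frac mr\Big(H-\frac1r-\frac\lambda t\xi\Big)\\&=\Big((m-2)\lambda'+\frac{m\lambda}t\Big)\frac\xi r+\frac{m-1}m\lambda'^2\xi^2-|\mathring A|^2 .\end{aligned}$$
Using (4.4) again, we obtain
$$\begin{aligned}\operatorname{div}(r^{-m}N)&=-r^{-m}k\,\xi,\\ \operatorname{div}(r^{1-m}Y)&=r^{-m}k\,\xi-r^{1-m}\Big[|\mathring A|^2+(m-1)\lambda'\Big(\frac\lambda t|X|^2-\frac{\lambda'}m\xi^2\Big)\Big],\\ r^{1-m}Y\cdot\nabla(b(t))&=r^{-m}t\lambda'b'\,\xi-r^{1-m}b'\lambda'(t-\lambda)|X|^2 .\end{aligned}$$
To get $\operatorname{div}Z$, add the first line, $b$ times the second, and the third. The terms linear in $\xi$ cancel by (4.1). Finally, $\frac\lambda t|X|^2\ge\frac{\lambda'}m\xi^2$ by Lemma 4(a). This proves (4.3). ∎

## 5. Recovering the energy at the boundary

In §§5–7, $E$ is admissible. Bars denote the quantities $p,N,H,t,r$ computed from $u_E$. Let $\Sigma_\varepsilon=\{u_E=\varepsilon\}$ and
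$$I_\varepsilon=\int_{\Sigma_\varepsilon\cap\{\bar p>1\}}\Big(\bar r^{-m}+b(\bar t)\,\bar r^{1-m}|\bar H|\Big).$$

**Proposition 7.** *Every small $\varepsilon>0$ is a regular value of $u_E$, and*
$$\lim_{\varepsilon\to0}I_\varepsilon=\int_{\partial E}(H_s^+/h)^{m/s}.$$

*Proof.* Cover $\partial E$ by finitely many coordinate cylinders in whose doubles $E$ is the subgraph of a Lipschitz function. By (2.1), these cylinders cover $\Sigma_\varepsilon$ for small $\varepsilon$. Work in one of them, and write $x=z+\delta e_n$ with $z\in\partial E$ and $\delta>0$ small. Constants below do not depend on $z$ or $\delta$.

*Step 1: the level sets are graphs.* We have $u_E(x)\asymp\delta$ and $|\nabla V_E(x)|\le C\delta^{-1-s}$. Since $\nu_n\ge c$ on the graph,
$$-\partial_nV_E(x)=\int_{\partial E}\frac{\nu_n(y)}{|x-y|^{n+s}}\ge c\,\delta^{-1-s}-C .$$
Thus, for small $\delta$,
$$c\le\partial_nu_E\le|\nabla u_E|\le C.\tag{5.1}$$
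So $\Sigma_\varepsilon$ is a smooth graph, consisting of the points $z+\delta_\varepsilon(z)e_n$ with $\delta_\varepsilon\asymp\varepsilon$. Its area element $1/\bar N_n$ is uniformly bounded. Also, $\bar t$ is uniformly bounded.

*Step 2: expansion of $u_E$.* Fix $z$ with $M(z)<\infty$. Let $\nu=\nu(z)$, let $d$ be the affine function $d(x)=(x-z)\cdot\nu$, and let $w=V_{\Pi_z}-V_E$. At $x=z+\delta e_n$ we have $d\asymp\delta$.

For $y\in E\cup\Pi_z$ we have $|x-y|\ge c\delta$, and hence $|x-y|\ge c(\delta+|y-z|)$. So for $j=0,1,2$,
$$\delta^j|\nabla^jw(x)|\le C\int_{E\triangle\Pi_z}\frac{\delta^j\,dy}{(\delta+|y-z|)^{n+s+j}}\le C\min\{M(z),\delta^{-s}\}.$$
By dominated convergence, as $\delta\to0$,
$$w(x)\to\tfrac12H_s(z),\qquad\delta\nabla w(x)\to0,\qquad\delta^2\nabla^2w(x)\to0 .$$

Now $u_E=d\,(1-\zeta)^{-1/s}$, where $\zeta=d^sw/c_0$. Here $1-\zeta=(d/u_E)^s\asymp1$ and $\delta^j|\nabla^j\zeta|\le C\min\{\delta^sM(z),1\}$. The chain rule gives the uniform bound
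$$|\nabla u_E-\nu|+\delta|\nabla^2u_E|\le C\delta^sM(z).\tag{5.2}$$
With $c_1=(1+s)/(2sc_0)$, it also gives, for fixed $z$ as $\delta\to0$,
$$\begin{aligned}u_E&=d+o(\delta),\\ \nabla u_E&=\big(1+c_1H_s(z)d^s\big)\nu+o(\delta^s),\\ \nabla^2u_E&=s\,c_1H_s(z)\,d^{s-1}\,\nu\otimes\nu+o(\delta^{s-1}).\end{aligned}$$
In particular $\bar N\to\nu$. Recall that $\bar p\bar H$ is the trace of $\nabla^2u_E$ on $\bar N^\perp$. The leading term of the Hessian is purely normal, so we conclude that
$$\frac{\bar p-1}{u_E^s}\to c_1H_s(z),\qquad u_E^{1-s}\bar H\to0.\tag{5.3}$$
By (5.1) and (5.2), both quantities are bounded in absolute value by $CM(z)$.

*Step 3: the limit.* Applied to the unit ball, (5.3) gives $(U'(t)-1)/U(t)^s\to c_1h$ as $t\downarrow1$. Where $\bar p>1$, (2.8) gives
$$\bar r^{-s}=\frac{U(\bar t)^s}{\bar t^{\,s}\,(U'(\bar t)-1)}\cdot\frac{\bar p-1}{u_E^s}.$$
Set $1/\bar r=0$ where $\bar p\le1$. Then
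$$\bar r^{-s}\le CM(z),\qquad \bar r^{-s}\to H_s^+(z)/h .$$
Where $\bar p>1$, (4.1) and (2.8) give $b(\bar t)\le C(u_E/\bar r)^{1-s}$. Hence
$$b(\bar t)\,\bar r^{1-m}|\bar H|\le C\,\bar r^{-(m-s)}\,u_E^{1-s}|\bar H| .$$
The right side is at most $CM(z)^{m/s}$, and it tends to $0$.

So the integrand of $I_\varepsilon$, extended by zero, is dominated by $CM^{m/s}$ and converges almost everywhere to $(H_s^+/h)^{m/s}$. The area element $1/\bar N_n$ converges boundedly to $1/\nu_n$. Dominated convergence and a partition of unity finish the proof. ∎

## 6. Exterior solutions and their flux at infinity

Besides linear elliptic theory [GT], we use the following classical estimate. It is the gradient bound of [LU, Chapter 4], followed by the linear $L^\ell$ estimates.

**(E)** *Suppose that a $C^2$ function $w$ satisfies $|w|\le K$ and $|\Delta w|\le K(1+|\nabla w|^2)$ in a domain. Then for every $\ell<\infty$ its $W^{2,\ell}$ norm on a compact subset is bounded in terms of $K$, $\ell$ and the sets. The same holds up to any smooth portion of the boundary on which $w$ has smooth Dirichlet data, with a bound depending also on those data.*

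Fix a ball $B_*\supset\overline E$. For small $\varepsilon$, let $\Omega_\varepsilon=\{u_E>\varepsilon\}$. Its boundary $\Sigma_\varepsilon$ is smooth and compact.

**Lemma 8.** *There is a solution $u_\varepsilon\in C^2(\overline{\Omega_\varepsilon})$ of (2.6) with*
$$\max\{\varepsilon,u_{B_*}\}\le u_\varepsilon\le u_E .$$
*It is smooth, up to the boundary, on the set $G_\varepsilon=\{x\in\overline{\Omega_\varepsilon}:|\nabla u_\varepsilon|>1\}$.*

*Proof.* Let $\underline u=\max\{\varepsilon,u_{B_*}\}$, so that $\underline u\le u_E$ in $\Omega_\varepsilon$. Let $T(x,a)$ be the point of $[\underline u(x),u_E(x)]$ nearest to $a$. For large $L$, consider on $D=\Omega_\varepsilon\cap B_L$ the problems
$$\Delta u-u=\tau\Big(\frac{\Psi(|\nabla u|)}{T(x,u)}-T(x,u)\Big),\qquad u=\tau u_E\ \text{ on }\partial D,\qquad 0\le\tau\le1 .$$
Evaluating at interior extrema shows that every solution satisfies $0\le u\le\max_{\overline D}u_E$. By (2.5) and (E), the solutions are bounded in $C^{1,1/2}(\overline D)$. The right side is locally Lipschitz in $(x,u,\nabla u)$. The Leray–Schauder theorem [GT, Theorem 11.3] therefore gives a solution $u\in C^{2,1/2}(\overline D)$ for $\tau=1$.

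Suppose $u-u_E$ has a positive maximum. It is attained at an interior point, where $\nabla u=\nabla u_E$ and $T=u_E$. By Proposition 5,
$$\Delta u>\Psi(|\nabla u_E|)/u_E\ge\Delta u_E$$
at that point, which is impossible.

Suppose $u-\underline u$ has a negative minimum. Choose $\varphi\in\{\varepsilon,u_{B_*}\}$ equal to $\underline u$ at the minimum point. Then $u-\varphi$ also has a minimum there. But $\Delta u<\Psi(|\nabla\varphi|)/\varphi=\Delta\varphi$, which is again impossible.

Thus $\underline u\le u\le u_E$, and $u$ solves (2.6). Let $L\to\infty$ along a subsequence, using (E) and the Schauder estimates. Smoothness on $G_\varepsilon$ follows by bootstrapping. ∎

Fix a radial function $\phi\in C_c^\infty(B_2)$ with $0\le\phi\le1$ and $\phi=1$ on $B_1$. Let $\phi_j(x)=\phi(x/j)$.

**Lemma 9.** *Let $u=u_\varepsilon$, and let $Z$ be the associated vector field. Then $\operatorname{supp}\nabla\phi_j\subset G_\varepsilon$ for large $j$, and*
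$$-\int Z\cdot\nabla\phi_j\to|S^m|\qquad\text{as } j\to\infty .$$

*Proof.* By Lemma 8 and (2.1), $u\asymp|x|^\gamma$ near infinity. The functions $w_j(x)=j^{-\gamma}u(jx)$ satisfy
$$w_j\Delta w_j=j^{2-2\gamma}\,\Psi(j^{\gamma-1}|\nabla w_j|).$$
By (2.5) and (E), every subsequence has a further subsequence converging in $C^1_{\rm loc}$ and weakly in $W^{2,2}_{\rm loc}$ on $\mathbb R^n\setminus\{0\}$. The limit satisfies
$$w\asymp|x|^\gamma,\qquad w\Delta w=\theta|\nabla w|^2\qquad\text{on }\mathbb R^n\setminus\{0\}.$$

If $n=2$, then $\log w-\gamma\log|x|$ is bounded and harmonic. If $n\ge3$, then $w^{1-\theta}\asymp|x|^{2-n}$ is harmonic, so its Kelvin transform is bounded and harmonic. In both cases, removability of the origin and Liouville's theorem give $w=a|x|^\gamma$ with $a>0$.

Consider the annulus $1\le|x|\le2$. There $p(jx)\to\infty$ uniformly. Hence $t(jx)\to\infty$, and $b(t(jx))$ converges uniformly to a constant. By (2.8) and Lemma 4(a),
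$$r_j(x):=\frac{r(jx)}j\to\frac{\gamma w}{|\nabla w|}=|x|\quad\text{uniformly}.$$
Moreover, $N_j(x):=N(jx)\to x/|x|$ uniformly and weakly in $W^{1,2}$. By (4.2),
$$j^mZ(jx)=r_j^{-m}N_j+b\,r_j^{1-m}\Big[\Big(\operatorname{div}N_j-\frac m{r_j}\Big)N_j-\nabla_{N_j}N_j\Big].$$
The bracket tends weakly to $0$, so $j^mZ(jx)\rightharpoonup x/|x|^n$. Therefore
$$-\int Z\cdot\nabla\phi_j=-\int j^mZ(jx)\cdot\nabla\phi(x)\,dx\to-\int\frac{x\cdot\nabla\phi}{|x|^n}\,dx=|S^m| .$$
These conclusions do not depend on the subsequence, so they hold for the whole sequence. ∎

## 7. Proof of Theorem 1

### The inequality

We prove that, for every small $\varepsilon$,
$$|S^m|+\int_{G_\varepsilon}\mathcal Q[u_\varepsilon]\le I_\varepsilon.\tag{7.1}$$
By Proposition 7, this implies (1.2). Write $u=u_\varepsilon$.

*The boundary flux.* We have $\varepsilon\le u\le u_E$, with equality throughout on $\Sigma_\varepsilon$. So on $\Sigma_\varepsilon\cap G_\varepsilon$,
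$$N=\bar N,\qquad H=\bar H,\qquad 1<p\le\bar p .$$
Hence $t\le\bar t$, $b(t)\le b(\bar t)$ and, by (2.8), $1/r\le1/\bar r$. By (4.2),
$$Z\cdot N=r^{-m}+b\,r^{1-m}\Big(\bar H-\frac mr\Big)\le\bar r^{-m}+b(\bar t)\,\bar r^{1-m}|\bar H|.\tag{7.2}$$

*Cutting off near $\{p=1\}$.* Let $\eta$ be smooth and nonincreasing, with $\eta=1$ on $(-\infty,0]$ and $\eta=0$ on $[1,\infty)$. Put $\eta_L=\eta(\log R-L)$ on $G_\varepsilon$. Where $\eta_L\neq0$ we have $U(t)\ge\varepsilon e^{-L-1}$, so $p$ stays away from $1$. Thus $\phi_j\eta_LZ$, extended by zero, is smooth and compactly supported in $\overline{\Omega_\varepsilon}$.

For large $j$, the divergence theorem, (7.2) and (4.3) give
$$I_\varepsilon\ge\int_{G_\varepsilon}\phi_j\eta_L\,\mathcal Q[u]-\int_{G_\varepsilon}\eta_L\,Z\cdot\nabla\phi_j-\int_{G_\varepsilon}\phi_j\,Z\cdot\nabla\eta_L.\tag{7.3}$$
Since $\eta'\le0$, completing the square gives
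$$Z\cdot\nabla\eta_L=\eta'(\log R-L)\,\big(r^{-m}X\cdot N+b\lambda'r^{1-m}|X|^2\big)\le|\eta'(\log R-L)|\,\frac{r^{-m-1}}{4b\lambda'} .$$

Fix $j$. At points of $\operatorname{supp}\phi_j$ where $\eta'(\log R-L)\ne0$, we have $R\ge e^L$. So $U(t)=u/R$ is uniformly small when $L$ is large. At these points, Lemma 4(b) and (4.1) give
$$b\lambda'\asymp t-1\asymp U(t)\ge\varepsilon/R .$$
Since $r\ge R$, it follows that $Z\cdot\nabla\eta_L\le C\varepsilon^{-1}e^{-mL}$ on $G_\varepsilon\cap\operatorname{supp}\phi_j$.

Let $L\to\infty$ in (7.3), and then $j\to\infty$. Fatou's lemma and Lemma 9 give (7.1).

### The equality case

Balls give equality by scaling. Conversely, suppose equality holds in (1.2). Then (7.1) and Proposition 7 give
$$\int_{G_\varepsilon}\mathcal Q[u_\varepsilon]\to0\qquad\text{as }\varepsilon\to0.\tag{7.4}$$
Let $O$ be the unbounded component of $\mathbb R^n\setminus\overline E$.

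*Step 1: a positive limit.* Fix a closed ball $B'$ disjoint from $\overline{B_*}$. Let $D\Subset O$ be a smooth bounded connected open set containing $B'$. Let $\varphi$ be harmonic in $D\setminus B'$, equal to $1$ on $B'$ and to $0$ on $\partial D$. Choose $a>0$ so small that $a\sup|\nabla\varphi|<1$ and $a\le\min_{B'}u_{B_*}$.

We claim that $u_\varepsilon\ge a\varphi$ on $D$ as soon as $\overline D\subset\Omega_\varepsilon$. Otherwise $u_\varepsilon-a\varphi$ has a negative minimum, attained on a compact subset of $D\setminus B'$. Near each minimum point we have $|\nabla u_\varepsilon|<1$. There the difference is harmonic, and hence locally constant. The set of minimum points would then be nonempty, open and compact, which is impossible.

Such sets $D$ exhaust $O$. So the functions $u_\varepsilon$ are locally bounded above and away from zero in $O$. By (E) and the Schauder estimates, a subsequence converges in $C^2_{\rm loc}(O)$ to a positive solution $u$ of (2.6), with $u_{B_*}\le u\le u_E$.

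*Step 2: the limit is the potential of a ball.* Since $u$ grows superlinearly, the set $\{x\in O:|\nabla u|>1\}$ is nonempty. Let $G_0$ be one of its components. The quantity $\mathcal Q$ depends continuously on $(u,\nabla u,\nabla^2u)$ where $u>0$ and $p>1$. So (7.4) gives $X=0$ and $\mathring A=0$ in $G_0$.

By (4.4) and (4.5), $\nabla r=N$ and $\nabla N=(I-N\otimes N)/r$. Therefore $R$ and $x_0=x-rN$ are constant in $G_0$. With $B=B_R(x_0)$, we get $G_0\subset\mathbb R^n\setminus\overline B$ and $u=u_B$ in $G_0$.

Let $x\in\overline{G_0}\setminus\overline B$. Then $u_E(x)\ge u_B(x)>0$, so $x\in O$. Also $|\nabla u(x)|=|\nabla u_B(x)|>1$, so $x\in G_0$. Since $\mathbb R^n\setminus\overline B$ is connected, it equals $G_0$. In particular, $E\subset B$.

*Step 3: $E=B$.* The function $u$ is positive and continuous in $O$, while $u_B=0$ on $\partial B$. Hence $\partial B\subset\partial O\subset\partial E$. For $z\in\partial B$,
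$$H_s^E(z)=hR^{-s}+2\int_{B\setminus E}|y-z|^{-n-s}dy .$$
If $|B\setminus E|>0$, the integral over $\partial B$ alone exceeds the right side of (1.2). So $|B\setminus E|=0$. Since $E$ is a Lipschitz open set, $E=B$. ∎

## 8. Proof of Theorem 3

We perturb the circle so that part of its curvature is carried by a null set. We may assume $s/2<\alpha<s$.

Take a probability measure $\mu$ on a Cantor set $K\subset\mathbb R/2\pi\mathbb Z$ of length zero, with $\mu(I)\le C|I|^{1-s+\alpha}$ for all intervals $I$. Let
$$\rho(x)=2|\sin(x/2)|,\qquad f=\rho^s*\mu .$$
Then $f$ is positive, and smooth outside $K$. Dyadic summation gives
$$\int_{\rho(x-y)<\delta}\rho(x-y)^{s-1}d\mu(y)+\delta\int_{\rho(x-y)\ge\delta}\rho(x-y)^{s-2}d\mu(y)\le C\delta^\alpha,$$
so $f\in C^{1,\alpha}$.

Define
$$\mathcal Lg(x)=\mathrm{p.v.}\int_{-\pi}^{\pi}\frac{g(x)-g(x+\varphi)}{\rho(\varphi)^{2+s}}\,d\varphi .$$
For $x\ne0$, the substitution $w=\cot(\varphi/2)$ gives
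$$\frac{\mathcal L(\rho^s)(x)}{\rho(x)^s}=2^{-1-s}\lim_{T\to\infty}\int_{-T}^T\Big((1+w^2)^{s/2}-\big|w+\cot\tfrac x2\big|^s\Big)dw .$$
Removing the shift by $\cot\frac x2$ changes the integral by $O(T^{s-1})$. So the right side is a constant $c_2>0$, independent of $x$. Integrating against $\mu$, we get
$$\mathcal Lf=c_2f\quad\text{outside }K.\tag{8.1}$$

For small $|\varepsilon|$, let $E_\varepsilon$ be the domain bounded by $\Gamma(x)=(1+\varepsilon f(x))e^{ix}$. Fix $x\notin K$, and write $y=x+\varphi$ and $\rho=\rho(\varphi)$. Then
$$\Gamma(y)-\Gamma(x)=(e^{iy}-e^{ix})(1+\varepsilon Q(\varphi)),$$
where
$$Q(\varphi)=\frac{f(x)+f(y)}2-\frac i2\big(f(y)-f(x)\big)\cot\frac\varphi2 .$$
Uniformly in $x$, we have $|Q|\le C$, $|Q(\varphi)-Q(0)|\le C\rho^\alpha$ and $|Q'|\le C\rho^{\alpha-1}$.

In the plane, the integrand of (1.1) is $|\Gamma(y)-\Gamma(x)|^{-s}\,d\arg(\Gamma(y)-\Gamma(x))$. Thus
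$$H_s(\Gamma(x))=\frac2s\int_{-\pi}^{\pi}\rho^{-s}\,|1+\varepsilon Q|^{-s}\Big(\frac12+\operatorname{Im}\frac{\varepsilon Q'}{1+\varepsilon Q}\Big)d\varphi.\tag{8.2}$$
In particular, $sh=\int\rho^{-s}$.

Integrate by parts and use $\cot^2(\varphi/2)=4\rho^{-2}-1$. The boundary terms at $\varphi=0$ cancel in the limit, because $f$ is smooth near $x$. We get
$$\int\rho^{-s}\operatorname{Im}Q'\,d\varphi=s\,\mathcal Lf(x)-\frac s4\int\rho^{-s}\big(f(x)-f(y)\big)d\varphi .$$
By (8.1), and since $\operatorname{Re}Q'=f'(y)/2$, the integral $\int\rho^{-s}Q'$ is bounded uniformly for $x\notin K$.

The factor $|1+\varepsilon Q|^{-s}/(1+\varepsilon Q)$ equals its value at $\varphi=0$, which is $1+O(\varepsilon)$, up to an error $O(|\varepsilon|\rho^\alpha)$. Moreover, $\rho^{2\alpha-1-s}$ is integrable. Hence (8.2) gives, uniformly for $x\notin K$,
$$\begin{aligned}H_s(\Gamma(x))&=h+\varepsilon\int\rho^{-s}\Big(\frac2s\operatorname{Im}Q'-\operatorname{Re}Q\Big)d\varphi+O(\varepsilon^2)\\&=h+\varepsilon(2c_2-sh)f(x)+O(\varepsilon^2).\end{aligned}$$
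Since $|\Gamma'|=1+\varepsilon f+O(\varepsilon^2)$, we conclude that
$$W_{s,1/s}(E_\varepsilon)=h^{1/s}\Big(2\pi+\varepsilon\,\frac{2c_2}{sh}\int_0^{2\pi}f\Big)+O(\varepsilon^2).$$
For small $\varepsilon<0$, this is less than $2\pi h^{1/s}=W_{s,1/s}(B_1)$. ∎

## References

[AM] V. Agostiniani, L. Mazzieri, *Monotonicity formulas in potential theory*, Calc. Var. Partial Differential Equations 59 (2020), Paper 6.

[BGSS] S. Blatt, G. Giacomin, J. Scheuer, A. Schikorra, *A fractional Willmore-type energy functional – subcritical observations*, arXiv:2306.16941.

[CCC] X. Cabré, M. Cozzi, G. Csató, *A fractional Michael–Simon Sobolev inequality on convex hypersurfaces*, Ann. Inst. H. Poincaré Anal. Non Linéaire 40 (2023), 185–214.

[Ch] B.-Y. Chen, *On a theorem of Fenchel–Borsuk–Willmore–Chern–Lashof*, Math. Ann. 194 (1971), 19–26.

[CM] C. Cederbaum, A. Miehe, *A new proof of the Willmore inequality via a divergence inequality*, arXiv:2401.11939.

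[CRS] L. Caffarelli, J.-M. Roquejoffre, O. Savin, *Nonlocal minimal surfaces*, Comm. Pure Appl. Math. 63 (2010), 1111–1144.

[DD] E. Döhrer, A. Dohmen, *A Fenchel theorem for the Gauss maps and uniqueness of minimizers of nonlocal curvature energies*, arXiv:2604.02042.

[DM] A. Dohmen, H. von der Mosel, *Round hyperspheres uniquely minimize most tangent-point energies*, arXiv:2611.22920.

[GP] B. Gustafsson, M. Putinar, *The exponential transform: a renormalized Riesz potential at critical exponent*, Indiana Univ. Math. J. 52 (2003), 527–568.

[GS] G. Giacomin, A. Schikorra, *Convex minimizing curves of the scaling-invariant nonlocal Willmore energy*, arXiv:2402.05267.

[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[JP] V. Julin, G. Palatucci, *A counterexample to the fractional Michael–Simon inequality*, arXiv:2610.27973.

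[LU] O. A. Ladyzhenskaya, N. N. Ural'tseva, *Linear and Quasilinear Elliptic Equations*, Academic Press, 1968.

[T1] V. G. Tkachev, *Subharmonicity of higher dimensional exponential transforms*, arXiv:0902.2742.

[T2] V. G. Tkachev, *Sharp pointwise gradient estimates for Riesz potentials with a bounded density*, arXiv:1803.11376.
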